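\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathsf X}
\newcommand{\g}{\mathsf g}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}

\title{Derivation of the Vlasov--Poisson--Boltzmann System from Charged Hard Spheres
with Vanishing Noise via Incremental Total Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
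We consider $N$ hard spheres of diameter $N^{-1/2}$ in the three-dimensional torus. They carry
charges of either sign, interact through the exact Coulomb force in the mean-field scaling, and
receive a velocity noise of strength $\sigma_N$. If $\sigma_N\to0$ and
$\sigma_N\sqrt{\log N}\to\infty$, we prove propagation of chaos in total variation towards the
Vlasov--Poisson--Boltzmann system, on every time interval on which its solution is regular.
The quantity we estimate is the cost of adding one sphere,
\[
D_N(t)=\big\|F^N_t-F^{N-1}_t\otimes f_t\big\|_{\mathrm{TV}} .
\]
The proof uses a Duhamel formula for this increment, a martingale replacement of empirical
measures by conditional laws, and a change of measure that makes the recoil of a collision
partner undetectable.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

\subsection{Motivation}

Particles in a dilute ionized gas are accelerated by the electric field they create together, and
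are deflected by binary collisions. The Vlasov--Poisson--Boltzmann system is the standard kinetic
model containing both effects. Each effect has been derived separately from particle dynamics.
This article derives the two together.

We first recall the kinetic model. Let $\T^3=\R^3/\mathbb Z^3$. The state of a particle is
$z=(x,v,q)\in\X:=\T^3\times\R^3\times\{-1,1\}$, where $q$ is its charge. Integrals over $\X$
include the sum over $q$. Let $\g$ be the mean-zero solution of $-\Delta\g=\delta_0-1$, and let
$K=-\nabla\g$ be the Coulomb force. The system reads
\begin{equation}\label{eq:VPB}
\partial_tf+v\cdot\nabla_xf+qE_f\cdot\nabla_vf=Q(f,f)+\sigma_0\Delta_vf,
\qquad E_f=K*\rho_f,\qquad \rho_f=\sum_q q\int f\ud v .
\end{equation}
The case of main interest is $\sigma_0=0$, but any $\sigma_0\in[0,1]$ is allowed. With $w=v-v_*$
and
\begin{equation}\label{eq:rule}
v'=v-(w\cdot\omega)\,\omega,\qquad v_*'=v_*+(w\cdot\omega)\,\omega,\qquad\omega\in\mathbb S^2,
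\end{equation}
the collision operator is
\[
Q(f,f)(z)=\sum_{q_*}\iint(w\cdot\omega)_+
\big[f(x,v',q)f(x,v_*',q_*)-f(x,v,q)f(x,v_*,q_*)\big]\ud\omega\ud v_* .
\]
If $f$ vanishes for one sign of $q$, this is the one-species system with a neutralizing background.

The particle system consists of $n\le N$ spheres of diameter $\eps:=N^{-1/2}$, with states
$Z_i=(X_i,V_i,q_i)$. Between collisions,
\begin{equation}\label{eq:particles}
\mathrm dX_i=V_i\ud t,\qquad
\mathrm dV_i=\frac1N\sum_{j\ne i}q_iq_jK(X_i-X_j)\ud t+\sqrt{2\sigma}\ud B_i ,
\end{equation}
where $\sigma\in(0,1]$ and the $B_i$ are independent Brownian motions. When $|X_i-X_j|=\eps$, the
two velocities change according to \eqref{eq:rule} with $\omega=(X_i-X_j)/\eps$. The initial law is
\[
F^n_0=\mathcal Z_n^{-1}\one_{\Omega_n}f_0^{\otimes n},\qquad
\Omega_n=\{Z\in\X^n:\ |x_i-x_j|\ge\eps\text{ for }i\ne j\},
\]
and $F^n_t$ denotes the law at time $t$. The physical system is $n=N$, which is in both the
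Boltzmann--Grad and the mean-field scaling. The systems with $n<N$ are auxiliary and keep the same
diameter and the same coupling $1/N$. In particular, $F^{n-1}_t$ is not a marginal of $F^n_t$.

\medskip
\noindent\textbf{Why the two limits are hard to combine.}
Derivations of the Boltzmann equation follow clusters of colliding particles. They use that a
particle moves on a known path, up to an error smaller than $\eps$, until it meets another one.
In \eqref{eq:particles} every pair interacts at all times, and the fluctuations of the field have
size at least $N^{-1/2}=\eps$. They are therefore large enough to decide which pairs collide.
Mean-field arguments, in turn, use that one particle has a small effect on any other. This fails at
each collision.

\medskip
\noindent\textbf{Relation to prior work and contribution.}
For uncharged spheres, the Boltzmann equation was derived for short times by Lanford
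\cite{Lanford} (see also \cite{GST}), and on the whole lifespan of a regular solution by Deng, Hani
and Ma \cite{DHM}. The long-time result has since been extended to short-range potentials
\cite{DJW,OpenAI}. These theorems need no noise, but they do not allow a long-range force.
Rezakhanlou \cite{Rez} treated a model with stochastic collisions. Linear equations for a Lorentz
gas in a prescribed force field are obtained in \cite{DR}.

For Coulomb particles without collisions, the three-dimensional Vlasov--Poisson equation has been
derived with an $N$-dependent cutoff \cite{LP,FP}. Duerinckx and Jabin \cite{DJ} removed the cutoff
in two dimensions, and Nam and Nguyen \cite{NN} treat sub-Coulomb forces in three dimensions with
vanishing noise. At fixed noise, following \cite{BJS}, the exact three-dimensional Coulomb force was
reached by Feng and Wang \cite{FW} for short times and by Jiang and Wu \cite{JW} for all finite
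times. None of these limits contains a collision operator. We know of no published derivation of the
nonlinear system \eqref{eq:VPB} from interacting particles, even for short times.

Our method comes from the work of Wang and Zhao \cite{WZ} on sequential diffusions, in which a
particle interacts only with its predecessors. They measure the error made in adding one particle to
the others. They then replace the empirical measure by an average of conditional laws, as in
\cite{WZZ}, and close the estimate along the particle index. Their model has an exact causal
structure, since the new particle does not act on the old ones. We show that this structure holds
approximately for \eqref{eq:particles}, although the new sphere changes the velocity of its
collision partners by an amount of order one. We obtain the following.
\begin{enumerate}
\item \emph{An incremental estimate.} Adding one sphere to the system is close, in total variation
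on the whole configuration space, to adding an independent particle with law $f_t$.
\item \emph{The kinetic limit.} All marginals and the electric field converge to those given by
\eqref{eq:VPB}. The Coulomb force is not modified, the data may be large, and the time interval is
limited only by the regularity of $f$.
\end{enumerate}
As in the hydrodynamic limit of Olla, Varadhan and Yau \cite{OVY}, the particles carry a weak noise
that disappears from the limiting equation.

\subsection{Main results}

Fix $T>0$. Throughout, $f\ge0$ is a classical solution of \eqref{eq:VPB} on $[0,T]$ with
$\int f_t=1$. We assume that, for some $A,\beta>0$,
\begin{equation}\label{eq:assume}
|\partial_{x,v}^{\,\mathbf a}f_t(z)|\le Ae^{-\beta|v|^2},\qquad|\mathbf a|\le2,\quad t\in[0,T].
\end{equation}
No lower bound on $f$ is needed. For a signed measure $\mu$, let $\|\mu\|$ be the total mass of
$|\mu|$. The increment and the small parameter are
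\begin{equation}\label{eq:Dn}
D_n(t):=\big\|F^n_t-F^{n-1}_t\otimes f_t\big\|,\qquad
r_N:=|\sigma-\sigma_0|+\frac1{\sigma\sqrt{\log N}} .
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:assume}. There are constants $C$ and $N_0$, depending only on $A,\beta,T$, such
that for all $N\ge N_0$ and $\sigma\in(0,1]$,
\[
\sup_{t\le T}D_N(t)\le\Upsilon_N:=C\,r_N\exp\!\big(C\sqrt{|\log r_N|}\big).
\]
\end{theorem}

Let $F^{N,k}_t$ be the $k$-particle marginal of $F^N_t$. Let $E_Z$ be the field of the configuration
$Z$ when each charge is spread radially inside its sphere; see \eqref{eq:EZ}. Outside the spheres
it equals the field of the point charges.

\begin{corollary}\label{cor:main}
Under the same assumptions, and with a larger $C$ in $\Upsilon_N$, for all $t\le T$ and $k\le N$,
\[
\big\|F^{N,k}_t-f_t^{\otimes k}\big\|\le k\,\Upsilon_N,\qquad
\E\big\|E_{Z(t)}-E_{f_t}\big\|_{L^2(\T^3)}^2\le\Upsilon_N .
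\]
In particular, if $\sigma=\sigma_N\to0$ and $\sigma_N\sqrt{\log N}\to\infty$, then chaos propagates
on $[0,T]$ and the limit is the Vlasov--Poisson--Boltzmann system without diffusion.
\end{corollary}

\begin{remark}[Rates and admissible solutions]
For $\sigma_0=0$ and $\sigma_N=(\log N)^{-1/4}$, the rate is $(\log N)^{-1/4+o(1)}$. At fixed noise
$\sigma=\sigma_0>0$ it is $(\log N)^{-1/2+o(1)}$. For one species and $\sigma_0=0$, Guo \cite{Guo}
constructed global solutions $f=M+\sqrt M\,h$ near a Maxwellian $M$, with $h$ bounded in Sobolev
spaces of any prescribed high order. By Sobolev embedding they satisfy \eqref{eq:assume} for every
$T$.
\end{remark}

\begin{remark}[The noise]
The proof needs the noise, and it says nothing about the deterministic dynamics $\sigma=0$.
Subsection~\ref{subsec:discussion} explains where the logarithm comes from.
\end{remark}

\paragraph{Proof strategy.}
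We insert $F^{n-1}_t\otimes f_t$ into the evolution of $n$ spheres and estimate the residual. The
evolution is a contraction in total variation, so errors that have already occurred need not be
followed. This is a particle version of the $L^1$ weak--strong stability arguments for the Boltzmann
and Vlasov equations \cite{Lions,LS}.

The residual has three parts. The Coulomb force exerted by the new sphere is removed by Girsanov's
theorem. The field acting on the new sphere is compared with $E_f$ by the martingale replacement.
The collisional part has mass of order one, and becomes small only after a further short time
$\tau$. During that time the noise blurs the place of the collision, so that many spheres could have
been the partner. Each of them could also have received the recoil from its own Brownian motion.
Averaging the corresponding likelihood ratios is a second use of the martingale replacement. The
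outcome is a linear integral inequality that bounds $D_n$ in terms of $D_{n-1}$.

\paragraph{Organization of the article.}
Section~\ref{sec:prelim} constructs the dynamics and records the energy balance.
Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:consequences} deduces
Corollary~\ref{cor:main}.

\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Notation and conventions.}
Constants $C$ depend only on $A,\beta,T$, and $N$ is large in terms of these. Particle numbers lie in
$[N-2\sqrt N,N]$, so that $n\eps^2=1+O(\eps)$. For measures, $\mu=\mu'+O(a)$ means
$\|\mu-\mu'\|\le Ca$. We identify densities with measures. By \eqref{eq:assume} and conservation of
energy in \eqref{eq:rule},
\[
|Q(f,f)|\le C(1+|v|)e^{-\beta|v|^2}.
\]

We write $S_s$ for the free evolution $\mathrm dX=V\mathrm ds$,
$\mathrm dV=\sqrt{2\sigma}\,\mathrm dB$ of one particle, acting on measures. Its kernel is a
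periodized Gaussian. For $s\le1$ and states $z,z'$ of the same charge, the explicit formula gives
\begin{equation}\label{eq:free}
\|S_s\delta_z\|_{L^\infty}\le C(\sigma s^2)^{-3},\qquad
\|S_s\delta_z-S_s\delta_{z'}\|\le C(\sigma s^3)^{-1/2}|z-z'| .
\end{equation}

\medskip
\noindent\emph{The field.}
Fix a smooth radial probability density supported in $\{|x|<1/2\}$, and let $\lambda$ be its
rescaling by $\eps$. This device goes back to Onsager \cite{Onsager}. Set
\begin{equation}\label{eq:EZ}
K_\eps=K*\lambda,\qquad E_Z(x)=\eps^2\sum_jq_jK_\eps(x-x_j).
\end{equation}
Since $\Delta\g=1$ away from the origin, the mean value property shows that $K_\eps=K$ on
$\{|x|\ge\eps/2\}$. It also shows that $\g*\lambda*\lambda-\g$ is a constant of size $O(\eps^2)$ on
$\{|x|\ge\eps\}$. Moreover $K_\eps(0)=0$. Hence, on $\Omega_n$, the force in \eqref{eq:particles}
is exactly $q_iE_Z(x_i)$, and
\begin{equation}\label{eq:onsager}
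\|E_Z\|_{L^2}^2=\eps^4\sum_{i\ne j}q_iq_j\g(x_i-x_j)+c,\qquad|c|\le C\eps,
\end{equation}
where $c$ does not depend on the positions. From $|K_\eps(x)|\le C(\eps+|x|)^{-2}$ we get
\begin{equation}\label{eq:K}
\|K_\eps\|_{L^1}\le C,\qquad\|K_\eps\|_{L^2}^2\le\frac C\eps,\qquad
\sup_x\ \eps^4\sum_j|K_\eps(x-x_j)|^2\le C\quad\text{for }Z\in\Omega_n .
\end{equation}
For the last bound, compare the sum with an integral over the disjoint balls $B(x_j,\eps/2)$.

\medskip
\noindent\emph{The dynamics.}
All forces used below are bounded, and smooth in the positions. The motion is therefore constructed
pathwise from one collision to the next. We send it to a cemetery state at the first \emph{singular
event}: an overlap, two simultaneous contacts, a grazing contact, or an accumulation of collisions.
The next lemma adapts Alexander's argument \cite{Alexander}.

\begin{lemma}\label{lem:wellposed}
For almost every initial configuration in $\Omega_n$ and every bounded force, almost surely no
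singular event occurs. Absolutely continuous laws on $\Omega_n$ remain absolutely continuous.
\end{lemma}

\begin{proof}
The motion is a function of the initial configuration and of the driving path
$b=\sqrt{2\sigma}B+\int\text{force}$. By Girsanov's theorem it suffices to treat zero force. Before
the first singular event, the kinetic energy is a local martingale plus a linear function of time.
So the vector $\mathbf v$ of all velocities is almost surely bounded on bounded time intervals.

Fix a continuous path $b$, a time horizon, a bound $R\ge1$ and a small step $h$. In this proof
constants may depend on $n,\eps,R$ and the horizon. Let $\varkappa$ be $\sqrt h$ plus the modulus of
continuity of $b$ at scale $h$. Call a pair close if its distance is at most $\eps+10Rh$. Let
$\mathcal B$ be the set of configurations with $|\mathbf v|\le R$ that have two close pairs, or a
close pair whose normal relative speed is at most $10\varkappa$. Its Lebesgue measure is at most
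$C(h^2+h\varkappa)$.

Starting from $|\mathbf v|\le R$ outside $\mathcal B$, one step contains at most one collision, and
this collision is binary and transversal. Such a step is injective and preserves Lebesgue measure.
Indeed, without a collision it is a shear followed by a translation. With a collision, take as
coordinates the collision time and the configuration and velocities at contact. In these coordinates
Lebesgue measure has density $\eps^2|w\cdot\omega|$ both before and after the step, and
\eqref{eq:rule} preserves this measure.

It follows that the initial data which keep $|\mathbf v|\le R$ and reach $\mathcal B$ at a grid time
have measure at most $C(h+\varkappa)$. Let $h\to0$, then $R\to\infty$, and apply Fubini's theorem.
The second assertion follows from the preservation of measure.
\end{proof}

We denote by $P_s$ the evolution of measures under the $n$-sphere dynamics, and by $P_s^*$ its action
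on functions. Then $\|P_s\mu\|\le\|\mu\|$. Suppose that two sphere systems start from the same
configuration and that their forces differ by $U\in\R^{3n}$. Girsanov's theorem and Pinsker's
inequality show that their path laws on $[0,s]$ are at distance at most
\begin{equation}\label{eq:pinsker}
\Big(\frac1{2\sigma}\,\E\int_0^s|U|^2\Big)^{1/2},
\end{equation}
where the expectation may be taken under either law.

\begin{lemma}\label{lem:energy}
We have $D_n(0)\le C\eps$. If $Z$ has law $F^n_t$ with $t\le T$, then
\begin{equation}\label{eq:balance}
\E|V_1|^2+\E\|E_Z\|_{L^2}^2=\int|v|^2f_t+\|E_{f_t}\|_{L^2}^2+O\big(\sqrt\eps+|\sigma-\sigma_0|\big).
\end{equation}
In particular, the left-hand side is at most $C$.
\end{lemma}

\begin{proof}
The law $F^n_0$ is $F^{n-1}_0\otimes f_0$ conditioned on the last sphere overlapping no other. This
event has probability at least $1-Cn\eps^3\ge1-C\eps$, which gives $D_n(0)\le C\eps$.

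It also follows that the two-particle marginal of $F^n_0$ has a density $\vartheta\le1+C\eps$ with
respect to $f_0^{\otimes2}$. Thus $\int(\vartheta-1)^2f_0^{\otimes2}\le C\eps$. Both $|v_1|^2$ and
$\g(x_1-x_2)$ belong to $L^2(f_0^{\otimes2})$. Hence \eqref{eq:onsager} and the Cauchy--Schwarz
inequality give \eqref{eq:balance} at $t=0$.

By \eqref{eq:onsager}, the quantity $\eps^2\sum_i|V_i|^2+\|E_Z\|_{L^2}^2$ is conserved by the forces
and by the collisions. By It\^o's formula its mean increases at rate $6n\eps^2\sigma$. By
\eqref{eq:VPB}, $\int|v|^2f_t+\|E_{f_t}\|_{L^2}^2$ increases at rate $6\sigma_0$.
\end{proof}

\section{Proof of the incremental total variation bound}\label{sec:proof}

We use a velocity cutoff $L$ and a short time $\tau$, to be chosen at the end, such that
\begin{equation}\label{eq:params}
2\le L\le\frac1{100\,\tau},\qquad0<\tau\le\sigma,\qquad\sigma\tau\log N\ge32L^2 .
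\end{equation}
Errors will be measured by
\begin{equation}\label{eq:eta}
\eta:=|\sigma-\sigma_0|+\sqrt{\tau/\sigma}+e^{-\beta L^2/8}.
\end{equation}
Note that $\tau\le\eta$ and $\sqrt{\sigma\tau}\le\eta$. By \eqref{eq:params}, each of $L^2$,
$1/\sigma$, $1/\tau$ and $1/\eta$ is at most $\log N$. So any negative power of $N$, multiplied by
fixed powers of $L$, $1/\sigma$ and $1/\tau$, is $O(\eta)$.

The proof has four steps. We write a Duhamel formula for the increment. We estimate the field and the
large velocities. We follow the collisional part of the residual for a time $\tau$. Finally we close
the resulting inequality along the particle number.

\subsection{Duhamel formula for the increment}\label{subsec:duhamel}

Set $m=n-1$. In this subsection $Z\in\Omega_m$ denotes the first $m$ spheres and $z$ the last one.
Let $\chi:\T^3\to[0,1]$ be smooth, radial and nondecreasing in $|y|$, with $\chi(y)=0$ for
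$|y|\le\eps+\eps^2$ and $\chi(y)=1$ for $|y|\ge\eps+2\eps^2$. Then $\int|\nabla\chi|\le C\eps^2$.
Put $\chi_Z(x)=\prod_{j\le m}\chi(x-x_j)$ and
\[
G_t:=F^m_t(\mathrm dZ)\,\chi_Z(x)f_t(z)\ud z=F^m_t\otimes f_t+O(\eps).
\]
The residual is $\cS_t:=F^m_t(\mathrm dZ)\,s_t(Z,z)\ud z$, where
\begin{equation}\label{eq:source}
\begin{aligned}
s_t:={}&\chi_Z\Big[Q(f_t,f_t)+q(E_Z-E_{f_t})\cdot\nabla_vf_t+(\sigma_0-\sigma)\Delta_vf_t\Big]\\
&+f_t\sum_{j\le m}(v-v_j)\cdot\nabla\chi(x-x_j)\prod_{k\ne j}\chi(x-x_k).
\end{aligned}
\end{equation}
By \eqref{eq:assume} and Lemma~\ref{lem:energy}, $\|\cS_t\|\le C$.

\begin{proposition}\label{prop:duhamel}
For $t\le T$,
\[
F^n_t=G_t-\int_0^tP_{t-r}\cS_r\ud r+O\big(\sqrt{\eps/\sigma}\big).
\]
Consequently,
\begin{equation}\label{eq:duhamel}
D_n(t)\le C\eta+\int_0^{(t-\tau)_+}\|P_\tau\cS_r\|\ud r .
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde P$ be the $n$-sphere dynamics in which the Coulomb force exerted by the last sphere is
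switched off. The forces of $P$ and $\tilde P$ differ by a vector $U$ with
$|U|^2=\eps^4\sum_{j\le m}|K_\eps(x_j-x)|^2$. By \eqref{eq:K},
\begin{equation}\label{eq:U}
|U|^2\le C,\qquad\langle G_r,|U|^2\rangle\le C\eps^4m\|K_\eps\|_{L^2}^2\le C\eps .
\end{equation}
We use a time step $h\to0$ at fixed $N$ and $\sigma$. The symbols $O_N$ and $o(1)$ refer to this
limit.

\emph{Step 1: one time step.} We claim that, uniformly in $r$,
\begin{equation}\label{eq:step}
G_{r+h}=\tilde P_hG_r+\int_r^{r+h}P_{r+h-r'}\cS_{r'}\ud r'+O_N(h^{3/2}).
\end{equation}
Let $P^\circ$ be the dynamics in which the last particle feels the field $E_Z$, but passes through
the other spheres without acting on them. Fix a path $Z(\cdot)$ of the $m$-sphere system. By
\eqref{eq:VPB},
\[
\big(\partial_t+v\cdot\nabla_x+qE_{Z(t)}\cdot\nabla_v-\sigma\Delta_v\big)(\chi_{Z(t)}f_t)
=s_t(Z(t),\cdot)
\]
for almost every $t$. This is a linear Fokker--Planck equation whose force is bounded and smooth in
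$x$. We apply Duhamel's formula to it and average over $Z(\cdot)$, using the Markov property. This
gives \eqref{eq:step} with $P^\circ$ in place of both $\tilde P$ and $P$, and with no error.

The dynamics $P^\circ$ and $\tilde P$ agree until the last sphere touches another. On the supports
of $G_r$ and $\cS_{r'}$, every gap between the last sphere and another one is at least $\eps^2$. A
contact within time $h$ thus requires a speed of at least $\eps^2/(2h)$. At fixed $N$ all velocity
moments are bounded, because the forces are bounded and collisions conserve kinetic energy. By
Chebyshev's inequality, replacing $P^\circ$ by $\tilde P$ costs $O_N(h^2)$. Under the integral,
\eqref{eq:pinsker} lets us replace $\tilde P$ by $P$ at a cost $O_N(\sqrt h)$. This proves
\eqref{eq:step}.

\emph{Step 2: summation.} Take $h$ dividing $t$, a test function $|\Phi|\le1$, and
$\Phi_k=P^*_{t-kh}\Phi$. Summing \eqref{eq:step} gives
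\begin{equation}\label{eq:telescope}
\Big\langle G_t-P_tG_0-\int_0^tP_{t-r}\cS_r\ud r,\ \Phi\Big\rangle
=\sum_k\big\langle G_{kh},(\tilde P_h^*-P_h^*)\Phi_{k+1}\big\rangle+o(1).
\end{equation}
For a given starting point, let $\cE_s$ be the density of the path law of $\tilde P$ with respect to
that of $P$ on $[0,s]$. Put $a=\E(\cE_h-1)^2$, and for bounded $\Psi$ put
$\operatorname{Var}\Psi=P_h^*(\Psi^2)-(P_h^*\Psi)^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|(\tilde P_h^*-P_h^*)\Psi|\le\sqrt{a\operatorname{Var}\Psi}.
\end{equation}
By It\^o's isometry,
\[
a=\frac1{2\sigma}\int_0^h\E\big[\cE_s^2|U|^2\big]\ud s
=\frac1{2\sigma}\int_0^h\tilde P_s^*|U|^2\ud s+O_N(h^{3/2}).
\]
Also $\tilde P_sG_{kh}=G_{kh+s}+O_N(h)$ for $s\le h$, by \eqref{eq:step}. Hence \eqref{eq:U} yields
\[
\mathsf a:=\sum_k\langle G_{kh},a\rangle\le C\eps/\sigma+o(1).
\]
Next consider
\[
\mathsf v:=\sum_k\langle G_{kh},\operatorname{Var}\Phi_{k+1}\rangle
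=\sum_k\big\langle G_{kh},P_h^*(\Phi_{k+1}^2)-\Phi_k^2\big\rangle .
\]
If $P_h^*$ is replaced by $\tilde P_h^*$, the last sum telescopes by \eqref{eq:step}, and is at most
$1+\int_0^t\|\cS_r\|\ud r+o(1)$. Since
$\operatorname{Var}(\Phi_{k+1}^2)\le4\operatorname{Var}\Phi_{k+1}$, this replacement costs at most
$2\sqrt{\mathsf a\mathsf v}$ by \eqref{eq:CS}. Thus $\mathsf v\le C+2\sqrt{\mathsf a\mathsf v}+o(1)$.
As $\eps\le\sigma$, we get $\mathsf v\le C+o(1)$.

By \eqref{eq:CS}, the sum in \eqref{eq:telescope} is at most $\sqrt{\mathsf a\mathsf v}$ in absolute
value. Letting $h\to0$ and using $G_0=F^n_0+O(\eps)$ proves the first assertion. For
\eqref{eq:duhamel}, use $\|P_{t-r}\cS_r\|\le\|P_\tau\cS_r\|$ when $r\le t-\tau$, and
$\|\cS_r\|\le C$ otherwise.
\end{proof}

\subsection{Replacement of the empirical measure}\label{subsec:replacement}

In this subsection $Z=(Z_1,\dots,Z_m)$ has law $F^m_t$. Let $\nu^j$ be the conditional law of $Z_j$
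given $Z_1,\dots,Z_{j-1}$, and let $F^{m,j}_t$ be the $j$-particle marginal. By symmetry and
projection,
\[
\|F^{m,j}_t-F^{m-1,j-1}_t\otimes f_t\|\le D_m(t),\qquad
\|F^{m,j-1}_t-F^{m-1,j-1}_t\|\le D_m(t).
\]
So a single increment controls all the conditional laws:
\begin{equation}\label{eq:conditional}
\E\|\nu^j-f_t\|=\|F^{m,j}_t-F^{m,j-1}_t\otimes f_t\|\le2D_m(t),\qquad1\le j\le m .
\end{equation}
The next lemma is the decomposition of \cite{WZ} into a martingale and a predictable part, in the
form that we need.

\begin{lemma}\label{lem:replace}
Let $W_1,\dots,W_m$ be i.i.d.\ and independent of $Z$. Let $\psi(z,W,y)$ be measurable, scalar or
vector valued, and set $\bar\psi(z,y)=\E\psi(z,W_1,y)$. Suppose that for some positive probability
density $\varpi(y)$ and all $z$,
\[
\E\int\frac{|\psi(z,W_1,y)|^2}{\varpi(y)}\ud y\le\Lambda^2,\qquad\int|\bar\psi(z,y)|\ud y\le\ell .
\]
Then
\[
\E\Big\|\frac1m\sum_{j\le m}\psi(Z_j,W_j,\cdot)-\int\bar\psi(z,\cdot)f_t(z)\ud z\Big\|_{L^1}
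\le\frac\Lambda{\sqrt m}+2\ell D_m(t).
\]
\end{lemma}

\begin{proof}
The functions $\psi(Z_j,W_j,\cdot)-\int\bar\psi(z,\cdot)\,\nu^j(\mathrm dz)$ are martingale
differences in $L^2(\mathrm dy/\varpi)$, for the filtration generated by $(Z_i,W_i)_{i\le j}$. Each
has second moment at most $\Lambda^2$. The norm of this space dominates the $L^1$ norm, so their
average contributes at most $\Lambda/\sqrt m$. The remaining term is
$\frac1m\sum_j\int\bar\psi(z,\cdot)(\nu^j-f_t)(\mathrm dz)$. By \eqref{eq:conditional} it contributes
at most $2\ell D_m(t)$.
\end{proof}

We apply this to the field. We also control large velocities by the modulated energy, in the spirit
of \cite{Serfaty}. Both bounds must be linear in $D_m$.

\begin{lemma}\label{lem:field}
For $t\le T$,
\begin{align}
\E\|E_Z-E_{f_t}\|_{L^1}&\le C\big(D_m(t)+\eta\big),\label{eq:field}\\
\E|V_1|^2+\E\|E_Z-E_{f_t}\|_{L^2}^2&\le\int|v|^2f_t+C\big(D_m(t)+\eta\big),\label{eq:modulated}\\
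\E\big[(1+|V_1|)\one_{|V_1|>L}\big]&\le C\big(LD_m(t)+\eta\big).\label{eq:tail}
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:replace} with $\psi(z,y)=qK_\eps(y-x)$ and $\varpi=1$ on $\T^3$. By
\eqref{eq:K}, $\Lambda/\sqrt m\le C\sqrt\eps$ and $\ell\le C$. Since $\rho_{f_t}$ is Lipschitz,
$K_\eps*\rho_{f_t}$ differs from $E_{f_t}$ by $O(\eps)$ uniformly. This proves \eqref{eq:field}.

Since $E_{f_t}$ is bounded, \eqref{eq:field} gives
$\E|\langle E_Z-E_{f_t},E_{f_t}\rangle|\le C(D_m(t)+\eta)$. Expanding $\|E_Z\|_{L^2}^2$ around
$E_{f_t}$ in \eqref{eq:balance} yields \eqref{eq:modulated}.

The law of $Z_1$ is within $D_m(t)$ of $f_t$. Therefore, by \eqref{eq:modulated},
\[
\E\big(|V_1|^2-\tfrac{L^2}4\big)_+=\E|V_1|^2-\E\big(|V_1|^2\wedge\tfrac{L^2}4\big)
\le\int\big(|v|^2-\tfrac{L^2}4\big)_+f_t+C\big(L^2D_m(t)+\eta\big).
\]
The integral is at most $Ce^{-\beta L^2/8}$. For $|v|>L\ge2$ we have
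$1+|v|\le\frac2L(|v|^2-L^2/4)$, and \eqref{eq:tail} follows.
\end{proof}

\subsection{The collision term after a short time}\label{subsec:collision}

Fix $t\le T-\tau$ and write $f=f_t$. We first show that one or two added spheres decouple from the
others during a time $\tau$, provided that their position is spread out.

Take $m$ spheres with law $F^m_t$, called \emph{hosts}. Add either one \emph{guest}, subject to an
extra bounded deterministic force $u(s)$, or two non-overlapping guests with $u=0$. Describe the
guests by the position $x$ of one of them, and by a parameter $\alpha$ that determines their
velocities, charges, relative position and $u$. Let $|\alpha|$ be the sum of their speeds and of
$\int_0^\tau|u|$. In the \emph{coupled} evolution all spheres interact. In the \emph{decoupled}
evolution the hosts evolve by themselves. The guests then ignore the hosts and feel no electric
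force, but they still collide with each other.

\begin{lemma}\label{lem:decouple}
Let $(x,\alpha)$ be distributed, independently of the hosts, according to a signed measure $\mu$
with $|\mu|\le\mathrm dx\otimes\pi(\mathrm d\alpha)$. Assume that the state of the guests is
absolutely continuous under $\mathrm dx\otimes\pi$. Then the joint distributions of $(x,\alpha)$ and
the configuration at time $\tau$, under the two evolutions, are at distance at most
\[
C\eta M,\qquad\text{where }M:=\int(1+|\alpha|)\ud\pi .
\]
\end{lemma}

\begin{proof}
The distance is bounded by integrating the distance at fixed $(x,\alpha)$ against
$\mathrm dx\otimes\pi$. In the decoupled evolution, the displacements of the guests and the paths of
the hosts do not depend on $x$. The mean speed of a guest is at most $C(1+|\alpha|)$, and that of a
host is at most $C$ by Lemma~\ref{lem:energy}.

The $\eps$-neighbourhood of a curve of length $l$ has volume at most $C\eps^2(\eps+l)$, as one sees by
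cutting the curve into pieces of length $\eps$. Apply this to the path of each guest relative to each
host. If $\zeta$ is the first time at which a guest touches or overlaps a host, we obtain
\[
\iint\mathbb P(\zeta\le\tau)\ud x\ud\pi\le Cm\eps^2(\eps+\tau)M\le C\eta M .
\]
Consider the intermediate system that follows the decoupled evolution until $\zeta$, and the coupled
one afterwards. It agrees with the decoupled evolution on $\{\zeta>\tau\}$. Its force differs from
the coupled force by a vector $U$ that vanishes after $\zeta$. By \eqref{eq:K}, before $\zeta$,
\[
|U|^2\le C+C\sum_{\text{guests}}|E_{Z(s)}(X_{\rm guest}(s))|^2,
\]
where $Z(s)$ is the configuration of the hosts. Integrating first in $x$ and using
Lemma~\ref{lem:energy},
\[
\iint\E\int_0^\tau|U|^2\ud s\ud x\ud\pi\le C\tau M .
\]
By \eqref{eq:pinsker} and the Cauchy--Schwarz inequality, the intermediate and coupled evolutions
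differ by at most $CM\sqrt{\tau/\sigma}$.
\end{proof}

We now compute a binary collision. Let $z_*$ denote the partner and $z$ the last sphere. Set
\[
\kappa:=(\sigma\tau)^{1/4},\qquad\cR:=\{|v|\le L,\ |v_*|\le L,\ |w\cdot\omega|\ge\kappa\}.
\]
With $\omega=(x-x_*)/|x-x_*|$, define the signed measure
\[
\Theta:=\eps^{-2}\,\one_\cR\ w\cdot\nabla\chi(x-x_*)\,f(z_*)f(z)\ud z_*\ud z .
\]
Its idealization at a single point is the positive measure
\[
\Pi:=\one_\cR\,(w\cdot\omega)_+\,f(x_*,v_*,q_*)f(x_*,v,q)\ud x_*\ud v_*\ud v\ud\omega ,
\]
with counting measure in $q_*,q$. Let $\Gamma^-$ and $\Gamma^+$ be the images of $\Pi$ under the
maps with values
\[
\big((x_*,v_*,q_*),(x_*,v,q)\big)\qquad\text{and}\qquad\big((x_*,v_*',q_*),(x_*,v',q)\big),
\]
respectively, and let $\bar\Gamma^\pm$ be their second marginals. By \eqref{eq:assume}, the cutoff
$\one_\cR$ removes from $\Theta$ and $\Pi$ a mass at most $C(e^{-\beta L^2/2}+\kappa^2)\le C\eta$.
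The weak form of $Q$ therefore gives
\begin{equation}\label{eq:Q}
\bar\Gamma^+-\bar\Gamma^-=Q(f,f)+O(\eta).
\end{equation}

\begin{lemma}\label{lem:pair}
Let $P^{\rm pair}$ be the evolution of two spheres without electric force. Then
\[
P^{\rm pair}_\tau\Theta=S_\tau^{\otimes2}(\Gamma^--\Gamma^+)+O(\eta).
\]
\end{lemma}

\begin{proof}
Write $x-x_*=\varrho\,\omega$. The radial measure $\eps^{-2}\varrho^2\partial_\varrho\chi\ud\varrho$
has mass $1+O(\eps)$. Replacing $f(x,v,q)$ by $f(x_*,v,q)$ in $\Theta$ costs $O(\eps)$. The outgoing
part $w\cdot\omega>0$ is then $\Pi$ times the radial measure. The incoming part is minus the same
measure, after the change $\omega\mapsto-\omega$, which leaves \eqref{eq:rule} unchanged.

It is thus enough to treat one pair in $\cR$ with $\eps+\eps^2\le\varrho\le\eps+2\eps^2$. We show
that its law at time $\tau$ is within $C\eta$ of that of two free particles started at $x_*$. Their
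initial velocities are $(v_*,v)$ in the outgoing case and $(v_*',v')$ in the incoming case. We call
this the ideal pair, and drive it by the same noise.

Put $h=\eps^{3/2}$. Consider the event that both paths $\sqrt{2\sigma}B_i$ are bounded by
$\sqrt\eps$ on $[0,h]$, and by $\kappa/10$ on $[0,\tau]$. By Doob's inequality, its complement has
probability at most $C(\sqrt\eps+\sigma\tau/\kappa^2)\le C\eta$.

On this event, during $[0,h]$ the direction joining the centres moves by at most $CL\sqrt\eps$. Until
a collision, the radial relative velocity is therefore $w\cdot\omega+O(L^2\sqrt\eps)$, and this error
is much smaller than $\kappa$. So an incoming pair collides before time $4\eps^2/\kappa<h$. It leaves
with velocities $(v_*',v')+O(L^2\sqrt\eps)$ and with normal relative velocity at least $\kappa/2$.

After that collision, or from time zero for an outgoing pair, the relative velocity along this fixed
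normal changes by at most $4\kappa/10$. It stays positive, so the spheres do not meet again. They
cannot meet around the torus either, since $L\tau\le1/100$.

Thus, on the above event, the pair moves freely on $[h,\tau]$, and at time $h$ it is within
$CL^2\sqrt\eps$ of the ideal pair. By the Markov property at time $h$ and \eqref{eq:free}, the two
laws at time $\tau$ differ by at most $C\eta+CL^2\sqrt{\eps/(\sigma\tau^3)}\le C\eta$.
\end{proof}

The next lemma is the main point. It states that the partner can be returned to the other spheres,
with or without its recoil, and that it then carries no information about the last sphere. For a
measure $\Gamma$ on $\X^2$, let $[F^{m-1}\otimes\Gamma]_j$ be the measure on $\X^{m+1}$ in which the
two arguments of $\Gamma$ occupy the places $j$ and $m+1$.

\begin{lemma}\label{lem:recoil}
For each choice of sign,
\[
\frac1m\sum_{j\le m}\big[F^{m-1}_{t+\tau}\otimes S_\tau^{\otimes2}\Gamma^\pm\big]_j
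=F^m_{t+\tau}\otimes S_\tau\bar\Gamma^\pm+O\big(LD_m(t)+\eta\big).
\]
\end{lemma}

\begin{proof}
Write $\Pi=f(z_*)\ud z_*\,\gamma_{z_*}(\mathrm d\xi)$, with $\xi=(v,q,\omega)$ and
\[
\gamma_{z_*}(\mathrm d\xi)=\one_\cR\,(w\cdot\omega)_+f(x_*,v,q)\ud v\ud\omega,\qquad
\|\gamma_{z_*}\|\le CL .
\]
Let $(\hat v_*,\hat v)$ be $(v_*',v')$ for the sign $+$, and $(v_*,v)$ for the sign $-$. We imitate
the recoil by the force
\[
u(s)=(\hat v_*-v_*)\Big(\frac4\tau-\frac{6s}{\tau^2}\Big),\qquad0\le s\le\tau .
\]
Controls of this kind are standard in kinetic Harnack inequalities \cite{GW}. Direct integration
gives
\[
\int_0^\tau u=\hat v_*-v_*,\qquad\int_0^\tau(\tau-s)u=\tau(\hat v_*-v_*),\qquad
\int_0^\tau|u|^2=\frac4\tau|\hat v_*-v_*|^2\le\frac{16L^2}\tau .
\]
By the first two identities, a free particle started at $z_*$ and pushed by $u$ has the law
$S_\tau\delta_{(x_*,\hat v_*,q_*)}$ at time $\tau$. For a Brownian path $B$ on $[0,\tau]$, set
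\[
\cE(z_*,\xi,B)=\exp\Big(\frac1{\sqrt{2\sigma}}\int_0^\tau u\cdot\mathrm dB
-\frac1{4\sigma}\int_0^\tau|u|^2\Big).
\]
Then $\E\cE=1$, and $\E\cE^2\le\exp(8L^2/(\sigma\tau))\le N^{1/4}$ by \eqref{eq:params}. Let
$p_{z_*,\xi}(y)$, $y\in\X$, be the density of $S_\tau\delta_{(x_*,\hat v,q)}$, and define
\[
\psi(z_*,B,y)=\int\cE(z_*,\xi,B)\,p_{z_*,\xi}(y)\,\gamma_{z_*}(\mathrm d\xi).
\]
Run the $m$-sphere system $Z(\cdot)$ on $[0,\tau]$ from the law $F^m_t$, with Brownian motions $B_j$.
Define measures $\mu_j$ on $\X^{m+1}$ by
\[
\langle\mu_j,\Phi\rangle=\E\int\psi(Z_j(0),B_j,y)\,\Phi(Z(\tau),y)\ud y .
\]
We evaluate these measures in two ways.

\emph{Averaging over $j$.} Apply Lemma~\ref{lem:replace} with $W_j=B_j$ and $\varpi$ proportional to
$(1+|v|)^{-4}$. Since $\E\cE=1$, we have $\int\bar\psi(z_*,\cdot)f(z_*)\ud z_*=S_\tau\bar\Gamma^\pm$
and $\ell\le CL$. By \eqref{eq:free} and $|\hat v|\le2L$,
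\[
\int p_{z_*,\xi}^2/\varpi\le CL^4(\sigma\tau^2)^{-3}.
\]
Minkowski's inequality then gives $\Lambda\le CL^3(\sigma\tau^2)^{-3/2}N^{1/8}$, so that
$\Lambda/\sqrt m\le C\eta$. As $Z(\tau)$ has law $F^m_{t+\tau}$,
\begin{equation}\label{eq:first}
\frac1m\sum_j\mu_j=F^m_{t+\tau}\otimes S_\tau\bar\Gamma^\pm+O\big(LD_m(t)+\eta\big).
\end{equation}

\emph{Fixing $j$.} Given the initial configuration, the mass of $\mu_j$ is
$\|\gamma_{Z_j(0)}\|\le CL$. We may therefore replace the initial law $F^m_t$ by
$F^{m-1}_t\otimes f$, with $f$ in place $j$, at a cost $CLD_m(t)$. The pair $(Z_j(0),\xi)$ is then
distributed according to $\Pi$, independently of the other spheres.

By the Cameron--Martin formula, the weight $\cE$ adds the force $u$ to sphere $j$. Apply
Lemma~\ref{lem:decouple} with sphere $j$ as the guest, with $\alpha=(v_*,q_*,\xi)$, and with
\[
\pi=A^2|w|\,e^{-\beta(|v|^2+|v_*|^2)}\ud v_*\ud v\ud\omega .
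\]
Since $\int_0^\tau|u|\le2|w|$, we have $M\le C$. In the decoupled evolution the hosts end with law
$F^{m-1}_{t+\tau}$, and the guest ends with law $S_\tau\delta_{(x_*,\hat v_*,q_*)}$. Adjoining the
variable $y$ with density $p_{z_*,\xi}$, we obtain
\begin{equation}\label{eq:second}
\mu_j=\big[F^{m-1}_{t+\tau}\otimes S_\tau^{\otimes2}\Gamma^\pm\big]_j+O\big(LD_m(t)+\eta\big).
\end{equation}
The lemma follows from \eqref{eq:first} and \eqref{eq:second}.
\end{proof}

\subsection{Upper-envelope closure}\label{subsec:closure}

We can now estimate the whole residual.

\begin{proposition}\label{prop:source}
For $t\le T-\tau$ and $m=n-1$,
\[
\|P_\tau\cS_t\|\le C\big(LD_m(t)+\eta\big).
\]
\end{proposition}

\begin{proof}
Write $\mathsf e=LD_m(t)+\eta$ and $f=f_t$. In the first line of \eqref{eq:source}, the field term
has mass $O(\mathsf e)$ by \eqref{eq:field}, and the diffusion term has mass $O(\eta)$. Removing
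$\chi_Z$ in front of $Q$ costs $O(\eps)$.

In the second line of \eqref{eq:source}, the $j$-th term has mass at most $C\eps^2(1+|v_j|)$ for a
given $Z$. We modify these terms in four steps, and record the cost after summing over $j$.
\begin{enumerate}
\item Restrict to $|v_j|\le L$. By \eqref{eq:tail}, this costs $O(\mathsf e)$.
\item Replace $F^m_t$ by $F^{m-1}_t\otimes f$, with $f$ in place $j$. This costs $O(LD_m(t))$.
\item Drop the factor $\prod_{k\ne j}\chi(x-x_k)$. It differs from $1$ only on a set of positions $x$
of volume $O(\eps)$, which does not depend on $z_j$. By \eqref{eq:assume}, this costs $O(\eps)$.
\item Insert $\one_\cR$. This costs $O(\eta)$.
\end{enumerate}
We arrive at
\[
\cS_t=F^m_t\otimes Q(f,f)+\eps^2\sum_{j\le m}\big[F^{m-1}_t\otimes\Theta\big]_j+O(\mathsf e).
\]
Apply $P_\tau$. We use Lemma~\ref{lem:decouple} with one guest for the first term, and with two guests
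for each of the others. In all cases $M\le C$ by \eqref{eq:assume}. Together with
Lemma~\ref{lem:pair}, this gives
\[
P_\tau\cS_t=F^m_{t+\tau}\otimes S_\tau Q(f,f)
+\eps^2\sum_{j\le m}\big[F^{m-1}_{t+\tau}\otimes S_\tau^{\otimes2}(\Gamma^--\Gamma^+)\big]_j
+O(\mathsf e).
\]
By Lemma~\ref{lem:recoil} and $m\eps^2=1+O(\eps)$,
\[
P_\tau\cS_t=F^m_{t+\tau}\otimes S_\tau\big(Q(f,f)+\bar\Gamma^--\bar\Gamma^+\big)+O(\mathsf e).
\]
The first term is $O(\eta)$ by \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $D_N\le2$, we may assume that $r_N$ is smaller than a constant depending only on $A,\beta,T$.
Choose
\begin{equation}\label{eq:choice}
L^2=\frac8\beta\log\frac1{r_N},\qquad\tau=\frac{32L^2}{\sigma\log N}.
\end{equation}
Then $\tau/\sigma\le32L^2r_N^2$. So \eqref{eq:params} holds when $r_N$ is small, and
$\eta\le CLr_N$.

Define the envelope $M_k(t)=\max_{N-k\le n\le N}D_n(t)$. By \eqref{eq:duhamel} and
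Proposition~\ref{prop:source}, for $0\le k\le\sqrt N$,
\[
M_k(t)\le C\eta+CL\int_0^tM_{k+1}(r)\ud r .
\]
We iterate this $k=\lfloor\sqrt N\rfloor$ times and use $M_k\le2$:
\[
D_N(t)=M_0(t)\le C\eta\,e^{CLT}+2\,\frac{(CLT)^k}{k!}.
\]
Since $L^2\le\log N$, the last term is at most $C/N\le Cr_N$. The first term is at most
$CLr_Ne^{CLT}$. By \eqref{eq:choice}, this is the claimed bound.
\end{proof}

\subsection{Discussion: the size of the noise and the sign of the energy}\label{subsec:discussion}

The logarithmic restriction on $\sigma$ comes from Lemma~\ref{lem:recoil}. Producing a recoil of size
$L$ by the noise in time $\tau$ gives a likelihood ratio with second moment
$\exp(CL^2/(\sigma\tau))$. This has to be small compared with the number of possible partners.
Lemma~\ref{lem:decouple} needs $\tau\ll\sigma$, and the two requirements together lead to
$\sigma^2\log N\gg1$. We do not expect this threshold to be optimal.

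Charges of both signs are allowed because the electrostatic energy is nonnegative, up to the small
constant in \eqref{eq:onsager}. Gravitating spheres do not have this property. Lemma~\ref{lem:energy}
then gives no bound on the velocities, and our proof does not apply.

\section{Convergence of the marginals and of the electric field}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By the triangle inequality and \eqref{eq:conditional} with $m=N$,
\[
\big\|F^{N,k}_t-f_t^{\otimes k}\big\|
\le\sum_{j=1}^k\big\|F^{N,j}_t-F^{N,j-1}_t\otimes f_t\big\|\le2kD_N(t).
\]
Theorem~\ref{thm:main} gives the first estimate.

For the field, Lemma~\ref{lem:energy} lets us assume that $r_N$ is small. Take $L$ and $\tau$ as in
\eqref{eq:choice}. Since the law of $Z_1(t)$ is within $D_N(t)$ of $f_t$,
\[
\E|V_1(t)|^2\ge\int(|v|^2\wedge L^2)f_t-L^2D_N(t)\ge\int|v|^2f_t-L^2D_N(t)-C\eta .
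\]
Inserting this in \eqref{eq:modulated} gives
\[
\E\big\|E_{Z(t)}-E_{f_t}\big\|_{L^2}^2\le C\big(L^2D_N(t)+\eta\big).
\]
The factor $L^2$ is absorbed by enlarging the constant in $\Upsilon_N$. Finally, if $\sigma_0=0$,
$\sigma_N\to0$ and $\sigma_N\sqrt{\log N}\to\infty$, then $r_N\to0$ and $\Upsilon_N\to0$.
\end{proof}

\end{document}
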